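\documentclass[10pt,oneside]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newcommand{\qed}{\hfill\rule{1.5mm}{1.5mm}\medskip}
\newcommand{\pf}[1]{\noindent\textit{#1.}\ }
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\mathrm{Int}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}
\begin{center}
{\LARGE\textbf{Approximation of analytic sets by algebraic sets: topological criteria and the optimal rate}}\vspace*{8mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $X$ be an analytic subset of pure dimension $k$ and codimension $p$ of a Runge domain in a nonsingular affine variety. If $X$ is nonsingular, we show that it is a limit of algebraic sets if and only if its complex cobordism class is algebraic on compact sets. For arbitrary singularities we give a homotopy criterion for $X$ to be, on compact sets, a holomorphic pull-back of an algebraic family with affine parameter space. In both cases $X$ is approximated by algebraic sets of degree at most $d$ with error $O(\exp(-cd^{1/\min(k,p)}))$. This rate is optimal.
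\end{abstract}

\section{Introduction}
By the Oka--Weil theorem, holomorphic functions on a Runge domain are limits of polynomials, and the Bernstein--Walsh--Siciak theorem gives the speed of convergence. For analytic sets one would like to know the same two things: which of them are limits of algebraic sets, and how fast the error decreases with the degree.

Approximation by Nash objects is well understood, both for maps (see \cite{DLS}, \cite{Lem}) and for sets (see \cite{AB}). The Zariski closure of a Nash set, however, usually has further branches in the domain, and these have to be removed. Bilski removed them for sets with proper projection onto a Runge domain \cite{B1} and for sets lying in a hyperplane \cite{B3}. A geometric rate for hypersurfaces with proper projection was obtained by Denkowska and Denkowski \cite{DD}. In general there are obstructions: an analytic subset of a domain in $\C^n$ whose cohomology class is nonzero on some compact set is not a limit of algebraic sets.

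We study both questions for an analytic subset $X$, of pure dimension $k$ and codimension $p$, of a Runge domain in an arbitrary nonsingular affine variety $M$. We call $X$ \emph{presentable} if on every relatively compact open set it can be written exactly as
$$X=\{z:(z,g(z))\in W\},$$
where $W\subset M\times\C^J$ is algebraic of pure codimension $p$ and $g$ is holomorphic (see Section~\ref{pre}; sets of this form were considered in \cite{B2}). A presentable set is a limit of algebraic sets, since $g$ may be replaced by a polynomial map. Our results are the following.

For nonsingular $X$ the first question is answered completely: $X$ is a limit of algebraic subsets of $M$ if and only if its complex cobordism class agrees, on each compact set, with an algebraic class of $M$. In that case $X$ is presentable (Theorem~\ref{main}(C)).

For arbitrary singularities, presentability obeys a homotopy principle. The pull-back of an algebraic set by a holomorphic map into \emph{any} nonsingular affine variety is presentable as soon as the map is homotopic to a regular one (Theorem~\ref{main}(A)). The target may be hyperbolic, so the map itself need not be a limit of regular maps. Moreover, every purely dimensional analytic subset of a contractible Runge domain is presentable, and so is every such set of dimension at most $n/2$ in a Runge domain in $\C^n$ (Theorem~\ref{main}(B), Corollary~\ref{co}).

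Every presentable set is approximated by algebraic sets of degree at most $d$ with error $O(\exp(-cd^{1/\min(k,p)}))$, and no better rate holds in general (Theorem~\ref{rate}). This applies in particular to the sets treated in \cite{B1}. We do not claim that every \emph{singular} limit of algebraic sets is presentable, and our constants are not effective.

The proofs start from Popescu's theorem, used as in \cite{CRS} and \cite{Lem}. It allows us to realize $X$ as an open and closed part of the zero set of $N$ functions on a product $U\times Z$, where $Z$ is an algebraic set that carries the singularities. Such data are an analytic version of Voevodsky's framed correspondences (see \cite{GP}, and \cite{EH} for their relation to cobordism). They have a class in stable cohomotopy. If this class is algebraic, we remove the unwanted zeros in three steps. We do it first continuously. Next we do it by maps that are polynomial along $Z$, using Vassiliev's simplicial resolutions \cite{Va} with Mostovoy's truncation \cite{Mo} (cf. \cite{Au}). Finally we do it holomorphically, by Gromov's Oka principle, in the spirit of \cite{F1}. For the cobordism criterion we also use a theorem of Koll\'ar and Voisin \cite{KV}.

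Section~\ref{prel} collects definitions and auxiliary facts. The main results are stated in Section~\ref{approx}, which contains the proof of the topological criteria. The rate is established in Section~\ref{speed}.

\section{Preliminaries}\label{prel}
\subsection{Runge domains and convergence}
Throughout, $M\subset\C^m$ is a nonsingular algebraic set of pure dimension $n=k+p$, where $k,p\geq1$. A \emph{polyhedron} is a compact set $K\subset M$ given by finitely many inequalities $|q_i|\leq c_i$ with polynomials $q_i$. It is polynomially convex, it is a finite complex of dimension at most $2n$, and $\Int K$ is Stein. The ring $\cO(K)$ of germs of holomorphic functions along $K$ is Noetherian \cite{Fr} and regular, and its maximal ideals are the ideals $\mathfrak m_z$ of the points $z\in K$. An open set $\Omega\subset M$ is a \emph{Runge domain} if each of its compact subsets lies in the interior of a polyhedron contained in $\Omega$. From now on $\Omega$ is a Runge domain and $X$ is an analytic subset of $\Omega$ of pure dimension $k$.

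Purely $k$-dimensional analytic sets $X_\nu$ converge to $X$ \emph{as chains} if they converge locally uniformly as closed sets, and every small $p$-dimensional disc transversal to $X$ at a regular point has intersection number one with almost all $X_\nu$. This is equivalent to the convergence of the currents of integration (see \cite{Ch}). We say that $X$ is a \emph{limit of algebraic sets} if $Y_\nu\cap\Omega\to X$ as chains for some purely $k$-dimensional algebraic sets $Y_\nu\subset M$. The error on a compact set $K$ is measured by
$$\delta_K(X,Y)=\max\Big\{\sup_{z\in X\cap K}\mathrm{dist}(z,Y),\ \sup_{z\in Y\cap K}\mathrm{dist}(z,X)\Big\}.$$
The degree of an algebraic set is the sum of the degrees of all its irreducible components. With this convention the B\'ezout inequality $\deg(Y\cap Y')\leq\deg Y\deg Y'$ always holds (see \cite{Fu}, Example 12.3.1).

\subsection{Pull-backs of algebraic sets}\label{pre}
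Let $V$ be a nonsingular affine variety, let $W\subset V$ be algebraic of pure codimension $p$, and let $\sigma:U\to V$ be holomorphic on an open set $U\subset\Omega$. We write $X=\sigma^*W$ on $U$ if the functions $F\circ\sigma$, $F\in I(W)$, generate the full ideal sheaf of $X\cap U$. The set $X$ is \emph{presentable} if for every open $U\subset\subset\Omega$ there are an integer $J$, a set $W\subset M\times\C^J$ as above, and a holomorphic map $g:U\to\C^J$ with $X=(\id,g)^*W$ on $U$.

\begin{lemma}\label{pop}
For every polyhedron $K\subset\Omega$ there are $V$, $W$, $\sigma$ such that $X=\sigma^*W$ near $K$.
\end{lemma}
\pf{Proof} Let $I=(f_1,\ldots,f_s)\subset\cO(K)$ be the ideal of $X$. It is radical and its minimal primes $\mathfrak p$ have height $p$. For each of them choose $p$ of the $f_i$ which form a regular system of parameters of $\cO(K)_{\mathfrak p}$. Choose also $u\notin\mathfrak p$ such that every $uf_i$ is a combination of these $p$ elements.

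By Popescu's theorem \cite{Po}, a regular Noetherian $\C$-algebra is a filtered colimit of smooth $\C$-algebras. Hence the finitely many elements and relations just chosen lift along a homomorphism $\C[V]\to\cO(K)$, with $V$ nonsingular and affine. This homomorphism is given by a holomorphic map $\sigma$ defined near $K$. Let $F_i$ be the lift of $f_i$, and let $\mathfrak q$ be the preimage of $\mathfrak p$.

In $\C[V]_{\mathfrak q}$ the ideal $(F_1,\ldots,F_s)$ has $p$ generators. They are linearly independent modulo $\mathfrak q^2$, because their images are so modulo $\mathfrak p^2$. Therefore $\{F_1=\ldots=F_s=0\}$ has an irreducible component of codimension $p$ whose ideal lies in $\mathfrak q$. Let $W$ be the union of these components, over all $\mathfrak p$. Then $I(W)$ contains the $F_i$ and is mapped into $\bigcap\mathfrak p=I$.\qed

\begin{lemma}\label{pert}
Let $X=(\id,g)^*W$ on $U$ and let $K\subset U_0\subset\subset U$, with $K$ compact and $U_0$ open. For a holomorphic map $g':U\to\C^J$ put $\varepsilon=\sup_U|g'-g|$ and $X'=\{z\in U_0:(z,g'(z))\in W\}$. There are $C,\alpha>0$ such that, for small $\varepsilon$, the set $X'$ has pure dimension $k$ and $\delta_K(X,X')\leq C\varepsilon^\alpha$. Moreover $X'\to X\cap U_0$ as chains when $\varepsilon\to0$.
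\end{lemma}
\pf{Proof} It suffices to argue near a point of $X\cap\overline{U_0}$. The set $W_0=\{(z,u):(z,g(z)+u)\in W\}$ has pure codimension $p$ and meets $\{u=0\}$ in $X$. In suitable local coordinates $z=(z',z'')\in\C^k\times\C^p$ it is a branched cover, of some degree $s$, of a polydisc in the variables $(z',u)$. The fibers of such a cover are locally H\"older continuous with exponent $1/s$.

Fix $z'$. For $0\leq t\leq1$, the points $z''$ with $(z,t(g'-g)(z))\in W_0$ stay in the union of the balls of radius $C\varepsilon^{1/s}$ about the at most $s$ points of $X$ over $z'$. In each connected component of this union, their number counted with intersection multiplicities is independent of $t$, hence positive. This gives the dimension of $X'$ and the estimate.

At a regular point of $X$, some $p$ elements of $I(W)$ have pull-backs with independent differentials. There $W$ is nonsingular and transversal to the graph of $g$, so $X'$ converges with multiplicity one.\qed

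\subsection{Existence of sections}
The first theorem below is a case of Gromov's Oka principle, stated in \cite{F2}. It follows from the version for stratified submersions (\cite{F4}, Theorem 8.3), the sprays over the strata being those of \cite{FP}, Corollary 1.8 and Lemma 7.1.

\begin{theorem}\label{oka}
Let $U$ be a Stein manifold and let $B\subset U\times\C^J$ be the trace of a closed analytic subset of $U\times\mathbf P^J$. Assume that every fiber $B_z$ has codimension at least two in $\C^J$. If some continuous map $U\to\C^J$ has graph disjoint from $B$, then so has some holomorphic map.
\end{theorem}

The second is Michael's selection theorem (\cite{Mi}, Theorem 1.2), applied to the fibers of the completely metrizable space $\mathcal P$.

\begin{theorem}\label{michael}
Let $K$ be a compact metric space of dimension at most $\nu$, let $E$ be a Banach space and let $\mathcal P\subset K\times E$ be open. If all fibers of $\mathcal P\to K$ are nonempty and $\nu$-connected, then this map has a continuous section.
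\end{theorem}

\subsection{Frames}
Let $Z\subset\C^e$ be an algebraic set of pure dimension $N-p$ and let $A\subset M$ be open. A \emph{frame} over $A$ is a pair $\xi=(\Gamma,\psi)$. Here $\Gamma\subset A\times Z$ is closed with proper projection to $A$, and $\psi$ is a holomorphic map from a neighborhood of $\Gamma$ in $A\times Z$ to $\C^N$ whose zero set is $\Gamma$. The fibers $\Gamma_z$ are then finite. No condition is imposed on $\dim\Gamma$.

Let $\cI_\xi$ be the ideal sheaf on $A\times Z$ with zero set $\Gamma$ which is generated near $\Gamma$ by the components of $\psi$. The frame \emph{represents} $X$ if the projection maps the complex space defined by $\cI_\xi$ isomorphically onto the reduced space $X\cap A$. It is \emph{algebraic} if $A=M$ and $\psi$ is the restriction of a regular map on $M\times Z$. In that case $\Gamma$ is a union of connected components of the zero set of this map, so it is algebraic and finite over $M$.

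We write $\pi^*$ for stable cohomotopy and $T^+$ for the one-point compactification of $T$. For a polyhedron $K\subset A$ put
$$\pi(K,Z)=\pi^{2N}\big((K\times Z)^+,\infty\big).$$
Compose $\psi$, on a small neighborhood of $\Gamma\cap(K\times Z)$, with the map $\C^N\to S^{2N}$ which collapses the complement of a sufficiently small ball about $0$. Extending by the base point, we obtain a class $[\xi]\in\pi(K,Z)$. It is additive for disjoint unions and invariant under continuous deformations with compact total zero set.

For $c\in\C$ the pair $(\Gamma\times\{c\},(\psi,t-c))$ is a frame for $Z\times\C$. Its class corresponds to $[\xi]$ under the suspension isomorphism $\pi(K,Z)=\pi(K,Z\times\C)$. We shall also use the following observation.

\medskip
\noindent($*$) If $\psi'\equiv\psi$ modulo $\cI_\xi^2$, then locally $\psi'=(\mathrm{Id}+Q)\psi$ with a matrix $Q$ vanishing on $\Gamma$. Hence $(\Gamma,\psi')$ is a frame with the same ideal sheaf and the same class as $\xi$.

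\begin{lemma}\label{frame}
If $X=\sigma^*W$ near a polyhedron $K$, then $X$ is represented near $K$ by a frame $\xi$. If moreover $\sigma|_K$ is homotopic to the restriction of a regular map $M\to V$, then $[\xi]$ is the class of an algebraic frame.
\end{lemma}
\pf{Proof} Embed $V$ in $\C^N$ as a closed subvariety and choose an algebraic complement $E$ of $TV$ in $V\times\C^N$. The map $S:E\to\C^N$, $S(v,w)=v+w$, is locally biholomorphic along the zero section. The set $Z=E|_W$ has pure dimension $N-p$. Near $\{(v,(v,0)):v\in W\}$, the equation $S(\zeta)-v=0$ defines a subspace of $V\times Z$ which projects isomorphically onto $W$. Its pull-back by $\sigma$ is a frame representing $X$, and its pull-back by a regular map is an algebraic frame. Homotopic maps give the same class.\qed

\subsection{Complex cobordism}
A proper holomorphic map $F\to M$ from a complex manifold of pure dimension $k$ has a class in $MU^{2p}(M)$ (see \cite{Qu}). Likewise a closed submanifold $X\subset\Omega$ has a class $[X]\in MU^{2p}(\Omega)$. An element of $MU^{2p}(M)$ is \emph{algebraic} if it is an integral combination of classes of projective morphisms from nonsingular varieties.

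The next lemma is a consequence of \cite{KV}. The passage from Chow groups to cobordism was carried out by Huang \cite{Hu}; we include a short argument for what we need.

\begin{lemma}\label{finite}
The algebraic classes are generated by the classes of finite morphisms $F\to M$ with $F$ nonsingular.
\end{lemma}
\pf{Proof} Let $A^*(M)$ be the algebraic cobordism of $M$ and let $\mathbf L$ be its coefficient ring. We use the following facts from \cite{LM}. Both are additively generated by projective morphisms from nonsingular varieties. One has $A^*(M)\otimes_{\mathbf L}\mathbf Z=CH^*(M)$. There is a natural map $A^p(M)\to MU^{2p}(M)$ compatible with push-forwards and Chern classes.

Let $G\subset A^*(M)$ be the subgroup generated by the elements $f_*(c_1(L_1)\cdots c_1(L_r))$, where $f:B\to M$ is flat and projective, $B$ is nonsingular and connected, and the $L_i$ are line bundles. It is an $\mathbf L$-submodule. By \cite{KV}, Theorem 1.6, such elements generate the Chow groups of a nonsingular projective compactification of $M$, hence those of $M$. Since $A^j(M)=0$ for $j>n$, descending induction on the degree gives $G=A^*(M)$.

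Take a generator of degree $p$. The fibers of $f$ have dimension $r-p$. Let $H$ be very ample on $B$ and put $u(d)=f_*\prod_ic_1(L_i\otimes H^d)\in MU^{2p}(M)$. Topologically, the $L_i$ and $H$ are pulled back from a product of projective spaces, whose cobordism ring has no torsion. There the product of Chern classes is a polynomial in $d$ with rational coefficients, as one sees from the logarithm of the formal group law. So some iterated difference of $u$ vanishes identically, and $u(0)$ is an integral combination of values $u(d)$ with $d$ large.

For large $d$, each $L_i\otimes H^d$ has a very ample linear system separating any $n+1$ points. The members containing a given variety of positive dimension then have codimension greater than $n=\dim M$. Consequently, for a fixed closed subvariety of $B$, a general member contains no positive-dimensional component of any of its fibers over $M$. Cutting successively by $r$ general members and using Bertini's theorem, we get a nonsingular variety which is finite over $M$ and has class $u(d)$.\qed

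\section{Approximation of analytic sets}\label{approx}
Our two main results read as follows.

\begin{theorem}\label{main}
Let $\Omega$ be a Runge domain in a nonsingular affine variety $M$, and let $X$ be an analytic subset of $\Omega$ of pure codimension $p$.

\smallskip
\noindent{\rm(A)} $X$ is presentable if and only if, near every polyhedron $K\subset\Omega$, one can write $X=\sigma^*W$ so that $\sigma|_K:K\to V$ is homotopic to the restriction of a regular map $M\to V$.

\smallskip
\noindent{\rm(B)} $X$ is presentable if $H_j(\Omega,\mathbf Z)=0$ for $j\geq2p$ and $H_{2p-1}(\Omega,\mathbf Z)$ has no torsion. It is also presentable if every compact subset of $\Omega$ can be deformed, within $\Omega$, into $\Omega\setminus X$.

\smallskip
\noindent{\rm(C)} If $X$ is nonsingular, the following conditions are equivalent:

{\rm(i)} $X$ is a limit of algebraic sets;

{\rm(ii)} for every polyhedron $K\subset\Omega$, the class $[X]|_K\in MU^{2p}(K)$ is the restriction of an algebraic class of $M$;

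{\rm(iii)} $X$ is presentable.
\end{theorem}

\begin{theorem}\label{rate}
Put $q=\min(k,p)$.

\smallskip
\noindent{\rm(A)} Let $X$ be presentable and let $K\subset\Omega$ be compact. There are $C,c>0$ and, for all large $d$, purely $k$-dimensional algebraic sets $Y_d\subset M$ such that
$$\deg Y_d\leq d,\qquad \delta_K(X,Y_d)\leq C\exp(-c\,d^{1/q}),$$
and $Y_d\to X$ as chains in a neighborhood of $K$.

\smallskip
\noindent{\rm(B)} Let $\Delta$ be the unit polydisc in $\C^k$ and let $\omega(d)\to\infty$. There are a compact set $K\subset\Delta\times\C^p$ and a holomorphic map $\Delta\to\C^p$ whose graph $X$ has the following property. For infinitely many $d$, every purely $k$-dimensional algebraic set $Y\subset\C^{k+p}$ of degree at most $d$ satisfies $\delta_K(X,Y)\geq\exp(-\omega(d)\,d^{1/q})$.
\end{theorem}

The graph in part (B) is presentable: it is given by $y=g(x)$. Theorem~\ref{rate} is proved in Section~\ref{speed}. All three parts of Theorem~\ref{main} rest on the following

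\begin{proposition}\label{key}
Let $p\geq2$ and let $\xi$ be a frame representing $X$ near a polyhedron $K\subset\Omega$. Assume that $[\xi]$ lies in the subgroup of $\pi(K,Z)$ generated by the classes of algebraic frames. Then $X=(\id,g)^*W$ on $\Int K$ for some algebraic $W\subset M\times\C^J$ of pure codimension $p$ and some holomorphic $g:\Int K\to\C^J$.
\end{proposition}

We begin with the topological lemma which will replace continuous maps by polynomial ones. The method is that of \cite{Va} and \cite{Mo}.

\begin{lemma}\label{vas}
Let $s\geq3$. Let $S$ be a locally compact semialgebraic set of real dimension at most $2N-3$, and let $P$ be a finite-dimensional real vector space. Let $\Phi:P\times\R\times S\to\C^N$ be continuous, semialgebraic, and affine in $(a,t)\in P\times\R$. Assume that

{\rm(a)} the projection $\Phi^{-1}(0)\to P\times\R$ is proper,

{\rm(b)} for any distinct $\zeta_1,\ldots,\zeta_j\in S$ with $j\leq2Ns$, the map $a\mapsto(\Phi(a,0,\zeta_i))_i$ is onto $(\C^N)^j$.

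\noindent Let $\cU$ be the set of $(a,t)$ for which $\Phi(a,t,\cdot)$ has no zeros, and let $\cU_0=\cU\cap\{t=0\}$. Then $\cU$ and $\cU_0$ are nonempty and simply connected, and the pair $(\cU,\cU_0)$ is $s$-connected.
\end{lemma}
\pf{Proof} Put $\rho=\dim P$ and let $\Sigma$ be the complement of $\cU$. It is closed and semialgebraic. A subscript $t$ will denote the slice over $t\in\R$. By (b), for every $t$ and every $j\leq2Ns$,
\begin{equation}\label{count}
\dim\{a:\Phi(a,t,\cdot)\mbox{ has at least $j$ zeros}\}\leq\rho-3j.
\end{equation}
Thus $\Sigma$ and $\Sigma_0$ have codimension at least three, which gives the first assertion. By the relative Hurewicz theorem it remains to show that $H_i(\cU_0)\to H_i(\cU)$ is bijective for $i\leq s$.

Applying a semialgebraic homeomorphism and a Veronese map, we may assume that $S$ is bounded and that any $2s$ distinct points of $\overline S$ are affinely independent. For $j\leq s$ let $\Delta^j$ be the set of triples $(a,t,y)$ such that $y$ lies in the convex hull of at most $j$ zeros of $\Phi(a,t,\cdot)$. It is semialgebraic and, by (a), proper over $P\times\R$. Let $C^j$ be the union of the open simplices with exactly $j$ vertices in $S$. A point of $C^j$ determines its set of vertices continuously. By (b), $\Delta^j\setminus\Delta^{j-1}$ is therefore an affine bundle over $\R\times C^j$. Hence it is homeomorphic, over $\R$, to the product of $\R$ with its slice over $0$.

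For a locally compact space $E$ over $\R$, let $\cH^i(E)$ be the $i$-th direct image with proper supports of the constant sheaf $\mathbf Z$. It is a sheaf on $\R$ with stalks $H^i_c(E_t)$. These sheaves are constant for $E=\Delta^j\setminus\Delta^{j-1}$. Kernels, cokernels and extensions of constant sheaves on $\R$ are constant, so all $\cH^i(\Delta^s)$ are constant.

Fix $t$ and consider the proper surjection $\Delta^s_t\to\Sigma_t$. Let $G\subset\Sigma_t$ be the closure of the set of those $a$ for which there are more than $s$ zeros. Outside $G$ the fibers are simplices. A fiber has dimension at most $s-1$ if the number of zeros is finite, and at most $2Ns$ in any case. By (\ref{count}), both $G$ and its preimage have dimension at most
$$\max\{\rho-3(s+1)+s-1,\ \rho-6Ns+2Ns\}\leq\rho-2s.$$
Hence $H^i_c(\Sigma_t)\to H^i_c(\Delta^s_t)$ is bijective for $i\geq\rho-2s+2$, and $\cH^i(\Sigma)$ is constant for these $i$. By the exact sequence of the pair $(P\times\R,\Sigma)$, the sheaf $\cH^i(\cU)$ is constant for $i\geq\rho-2s+3$. In this range the Leray spectral sequence gives
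$$H^i_c(\cU_0)\cong H^1_c(\R,\cH^i(\cU))\cong H^{i+1}_c(\cU).$$

Every class on the left comes from an open set $O\subset\subset\cU_0$, and $O\times I\subset\cU$ for a small interval $I$ about $0$. By naturality the isomorphism sends it to its product with the generator of $H^1_c(I)$. So, up to sign, it is Poincar\'e dual to the map $H_{\rho-i}(\cU_0)\to H_{\rho-i}(\cU)$ induced by inclusion. This map is thus bijective in degrees at most $2s-3$, and $2s-3\geq s$.\qed

\pf{Proof of Proposition~\ref{key}} Since $\dim Z<N$, there are linear forms $\ell_1,\ldots,\ell_N$ on $\C^e$ with no common zero among the points at infinity of $Z$. Let $\zeta$ denote the coordinates of $\C^e$, and let $R$ be $\cO(K)$ or $\C[M]$. We call $\varphi\in R[\zeta]^N$ \emph{monic of degree} $D\geq1$ if every $\varphi_j-\ell_j^D$ has degree less than $D$ in $\zeta$.

The zeros in $Z$ of a monic map stay bounded as long as its coefficients do. So a monic map, with its whole zero set, is a frame. \emph{The class of this frame is zero.} Indeed, the lower terms can be deformed linearly to constants $-c_j$, where $(c_j)$ is not in the image of $(\ell_j^D):Z\to\C^N$.

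\begin{claim}\label{interp}
Let $\theta=(\Gamma,\psi)$ be a frame near $K$ and $R=\cO(K)$, or an algebraic frame and $R=\C[M]$. Let $\mathfrak a\subset R[\zeta]$ be the ideal of polynomials which are sections of $\cI_\theta^2$. Then, over $K$, the zero set of $\mathfrak a$ is $\Gamma$. For every large $D$ there is a monic $\varphi\in R[\zeta]^N$ of degree $D$ with $\varphi\equiv\psi$ modulo $\cI_\theta^2$.
\end{claim}
\pf{Proof of Claim~\ref{interp}} As $\Gamma$ is finite over the base, the direct image of $\cO/\cI_\theta^2$ is coherent. Its sections (regular sections in the algebraic case) form a finite $R$-algebra $\mathcal A$. The quotient $\mathcal A/\mathfrak m_z\mathcal A$ is the algebra of a finite subscheme of $\C^e$ with support $\Gamma_z$, so $\C[\zeta]$ maps onto it. By Nakayama's lemma $\mathcal A=R[\zeta]/\mathfrak a$. Reducing modulo $\mathfrak m_z$ gives the first assertion.

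Lift the class of $\psi_j$ to $\psi_j'\in R[\zeta]$. Since $\ell_j$ is integral over $R$ in $\mathcal A$, there is a monic polynomial $w_j$ in one variable over $R$ with $w_j(\ell_j)\in\mathfrak a$. Take $\varphi_j=\psi_j'+\ell_j^{D-\deg w_j}w_j(\ell_j)$.\qed

\pf{Proof of Proposition~\ref{key} (continuation)} Apply the claim to an algebraic frame $\eta$. By ($*$), the remaining zeros of $\varphi$ form an algebraic frame of class $-[\eta]$. The hypothesis therefore yields algebraic frames $\eta_i$ with $[\xi]+\sum[\eta_i]=0$.

Replace $Z$ by its product with an affine space, and place $\xi$ and the $\eta_i$ over distinct points of that space. We may then assume that these frames are disjoint and that $N>n$. (The $\ell_j$ are chosen anew.) Their union is a frame $\theta=(\Gamma,\psi)$ near $K$ with
$$[\theta]=0,\qquad\Gamma=\Gamma_X\sqcup\Gamma_F,$$
where $\Gamma_X$ comes from $\xi$ and $\Gamma_F$ from the $\eta_i$. Let $\mathfrak b\subset\C[M][\zeta]$ be the ideal of the subscheme with support $\Gamma_F$ defined by the $\eta_i$. The quotient by $\mathfrak b$ is finite over $\C[M]$.

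Put $s=2n+1$ and let $\mathfrak a$ be the ideal of Claim~\ref{interp} for $\theta$. Fix finitely many generators of $\mathfrak a$. Let $b_1,\ldots,b_L$ be all products of one such generator, a monomial in $\zeta$ of degree less than $2Ns$, and a basis vector of $\C^N$. Choose $D$ greater than the degrees of the $b_l$, and so large that:
\begin{itemize}
\item $\mathfrak b$ is generated by elements of degree less than $D$;
\item $\mathfrak b$ contains the components of a monic $\varphi^0\in\C[M][\zeta]^N$ of degree $D$;
\item there is a monic $\varphi^*\in\cO(K)[\zeta]^N$ of degree $D$ with $\varphi^*\equiv\psi$ modulo $\cI_\theta^2$.
\end{itemize}
For $a\in\C^L$ the map $\varphi_a=\varphi^*+\sum a_lb_l$ is monic. By Claim~\ref{interp}, Lagrange interpolation and ($*$), we have:

\medskip
\noindent(P1) for $z\in K$, the values of $\varphi_a(z,\cdot)$ at any $2Ns$ distinct points of $Z\setminus\Gamma_z$ can be prescribed by a choice of $a$;

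\smallskip
\noindent(P2) in a neighborhood of $\Gamma\times\C^L$, the zero set of $\varphi_a(z,\zeta)$ is $\Gamma\times\C^L$.

\medskip
We shall find a holomorphic map $a(z)$ such that $\varphi_{a(z)}(z,\zeta)$ vanishes only on $\Gamma$.

\begin{claim}\label{cont}
There is a continuous semialgebraic map $h:K\times Z\to\C^N$, with compact support disjoint from $\Gamma$, such that $\varphi^*+h$ has no zeros outside $\Gamma$.
\end{claim}
\pf{Proof of Claim~\ref{cont}} We work over $K$. The zero set of $\varphi^*$ is a disjoint union of compact sets $\Gamma\sqcup\Gamma'$, and the class of $(\Gamma',\varphi^*)$ is $-[\theta]=0$. Triangulate $T=(K\times Z)^+$ so that $T_0=\Gamma\cup\{\infty\}$ is a subcomplex. Let $T'$ be the complement of an open regular neighborhood of $T_0$ whose closure misses $\Gamma'$, and let $\partial T'$ be its frontier in $T$.

The map $\varphi^*:\partial T'\to\C^N\setminus\{0\}$ defines $u\in\pi^{2N-1}(\partial T')$. The coboundary of $u$ lies in $\pi^{2N}(T',\partial T')=\pi^{2N}(T,T_0)$. Its image in $\pi^{2N}(T,\infty)$ is, up to sign, the class of $(\Gamma',\varphi^*)$, which is zero. But $\pi^{2N}(T,T_0)\to\pi^{2N}(T,\infty)$ is injective, because $\dim T_0\leq2n<2N-1$. Hence $u$ extends to a stable class on $T'$.

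Since $\dim T'\leq2n+2N-2p\leq4N-4$, Freudenthal's theorem shows that $\varphi^*|_{\partial T'}$ extends to a map $\Psi:T'\to\C^N\setminus\{0\}$. Put $h=\Psi-\varphi^*$ on $T'$ and $h=0$ elsewhere. Finally, approximate $h$ by a real polynomial map multiplied by a semialgebraic cut-off function.\qed

\begin{claim}\label{poly}
There is a continuous map $a:K\to\C^L$ such that $\varphi_{a(z)}(z,\cdot)$ has no zeros in $Z\setminus\Gamma_z$, for every $z\in K$.
\end{claim}
\pf{Proof of Claim~\ref{poly}} Consider the zeros of $\varphi_a(z,\zeta)+th(z,\zeta)$ with $(z,\zeta)\notin\Gamma$. By (P2), monicity and the condition on the support of $h$, they form a set which is proper over $K\times\C^L\times\R$. The complement $\cU$ of its image is therefore open. By Claim~\ref{cont}, each fiber $\cU_z$ contains $(a,t)=(0,1)$. By (P1), Lemma~\ref{vas} applies to $\cU_z$ with $S=Z\setminus\Gamma_z$, whose real dimension is $2N-2p\leq2N-4$.

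Let $E$ be the affine Banach space of paths in $\C^L\times\R$ which start at $(0,1)$ and end in $\C^L\times\{0\}$. Let $\mathcal P\subset K\times E$ be the open set of pairs $(z,\gamma)$ with $\gamma$ contained in $\cU_z$. Its fiber over $z$ is the homotopy fiber of the inclusion of $\cU_z\cap\{t=0\}$ in $\cU_z$. By Lemma~\ref{vas} it is nonempty and $2n$-connected. Theorem~\ref{michael} gives a continuous section, and we take for $a(z)$ the end point of the path.\qed

\pf{Proof of Proposition~\ref{key} (end)} Put $U=\Int K$ and
$$B'=\{(z,a,\zeta)\in U\times\C^L\times Z:\varphi_a(z,\zeta)=0,\ (z,\zeta)\notin\Gamma\}.$$
Its image $B$ in $U\times\C^L$ is closed, by (P2) and monicity. The equations are polynomial in $(a,\zeta)$, so $B'$ is a difference of analytic subsets of $U\times\mathbf P^L\times\mathbf P^e$, and its closure is analytic. By Remmert's theorem the closure of $B$ in $U\times\mathbf P^L$ is analytic. By (P1), $\dim B_z\leq(L-N)+(N-p)\leq L-2$. So by Theorem~\ref{oka} the map $a$ of Claim~\ref{poly} can be replaced by a holomorphic map on $U$. In view of ($*$), the components of
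$$\varphi(z,\zeta)=\varphi_{a(z)}(z,\zeta)$$
then generate $\cI_\theta$ on the whole of $U\times Z$.

It remains to discard $\Gamma_F$, which is possible because it is algebraic. Let $\beta_1,\ldots,\beta_J$ generate the $\C[M]$-module of $N$-tuples of elements of $\mathfrak b$ of degree less than $D$. The components of $\varphi-\varphi^0$ have degree less than $D$ and vanish on the complex space defined by $\mathfrak b$. Analytification is exact and commutes with finite direct images. Hence Theorem B of Cartan gives a holomorphic map $g:U\to\C^J$ with $\varphi=\varphi^0+\sum g_l\beta_l$. Define a regular map on $M\times\C^J\times Z$ by
$$\Phi(z,u,\zeta)=\varphi^0(z,\zeta)+\sum u_l\beta_l(z,\zeta).$$
Outside $\Gamma_F$ the $\beta_l$ span $\C^N$. So $\{\Phi=0,\ (z,\zeta)\notin\Gamma_F\}$ is an affine bundle over $(M\times Z)\setminus\Gamma_F$, of pure dimension $n+J-p$. Its closure $\widetilde W$ is finite over $M\times\C^J$, by monicity. The image $W$ of $\widetilde W$ is therefore algebraic of pure codimension $p$.

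Consider a point $(z,g(z),\zeta)$ with $(z,\zeta)\in\Gamma_F$, and let $\mathfrak m$ be its maximal ideal. At this point the components of $\varphi$ generate $\mathfrak b\cO$, and those of $\Phi-\varphi$ lie in $\mathfrak m\mathfrak b\cO$. By Nakayama's lemma the components of $\Phi$ generate $\mathfrak b\cO$, so the point is not in $\widetilde W$. Consequently $\widetilde W$ has no point over $(z,g(z))$ if $z\notin X$, and exactly one, coming from $\Gamma_X$, if $z\in X$.

At that point the fiber of the complex space $\{\Phi=0\}$ over $M\times\C^J$ is a reduced point, because $\xi$ represents $X$. So the projection embeds the germ of this space. The image is a germ with support $W$ whose ideal pulls back by $(\id,g)$ to the ideal of $X$. The ideal of $W$ contains this ideal, and its pull-back vanishes on $X$. Thus $X=(\id,g)^*W$ on $U$.\qed

\pf{Proof of Theorem~\ref{main}} We first deal with the easy implications. The condition in (A) is necessary, since $(\id,g)$ is homotopic to $(\id,0)$. A presentable set is a limit of algebraic sets by the Oka--Weil theorem, Lemma~\ref{pert} and a diagonal argument; one keeps the $k$-dimensional components of the preimages of $W$. This gives (iii)$\Rightarrow$(i) in (C).

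Assume (i), with $Y_\nu\to X$. Near each point of $X$ the sets $Y_\nu$ are eventually one-sheeted covers of $X$. So near $K$ they are graphs of small sections in a holomorphic tubular neighborhood of $X$. For large $\nu$, a resolution of $Y_\nu$ which is an isomorphism over the regular part then defines an algebraic class whose restriction to $K$ is $[X]|_K$. Thus (ii) holds.

Now let $p\geq2$. The condition in (A) is sufficient by Lemma~\ref{frame} and Proposition~\ref{key}.

For (B), fix a polyhedron $K$. Let $K'\supset K$ be a larger one, and let $\xi$ be a frame representing $X$ near $K'$ (Lemmas~\ref{pop} and~\ref{frame}). We show that $[\xi]$ vanishes in $\pi(K,Z)$ if $K'$ was taken large enough. If $K$ can be deformed off $X$ within $K'$, this follows from homotopy invariance.

Under the homological hypothesis, choose polyhedra $K=K_0\subset K_1\subset\ldots\subset K_{4n}=K'$ in $\Omega$ such that each inclusion kills $H_j$ for $j\geq2p$ and kills the torsion of $H_{2p-1}$. By the universal coefficient theorem, $H^j(K_{i+2},G)\to H^j(K_i,G)$ is zero for $j\geq2p$ and every abelian group $G$. The functor $\pi(\cdot,Z)$ is the degree zero part of a generalized cohomology theory. By the Atiyah--Hirzebruch spectral sequence, it has a natural filtration whose quotients are subquotients of the groups $H^j(\cdot,\pi^{2N-j}(Z^+,\infty))$, $j\leq2n$. These groups vanish for $j<2p$, because $\dim Z^+=2N-2p$. So each restriction from $K_{i+2}$ to $K_i$ raises the filtration, and $\pi(K',Z)\to\pi(K,Z)$ is zero for every $Z$. Proposition~\ref{key} now gives (B).

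Next assume (ii) in (C) and fix $K$. By Lemma~\ref{finite}, $[X]|_K=\sum\pm[F_i]|_K$ with $F_i$ nonsingular and finite over $M$. For large $b$ let $G_b$ be the affine variety of idempotent $2b\times2b$ matrices of rank $b$, and let $\gamma$ be the bundle of their images. The variety $G_b$ is homotopy equivalent to the Grassmannian of $b$-planes in $\C^{2b}$. Let $Z$ be the total space of an algebraic bundle $E$ on $G_b$ such that $TG_b\oplus\gamma\oplus E$ is trivial. Then $TZ\oplus\gamma$ is trivial on $Z$. Put $N=\dim Z+p$.

By Atiyah duality \cite{At}, $Z^+$ is dual to the Thom spectrum of $-TZ$. Hence $\pi(K,Z)$ is the group of stable maps from $K$, with a disjoint base point, to $\Sigma^{2p-2b}\mathrm{Th}(\gamma)$. For $b>n$ the natural map
\begin{equation}\label{duality}
\pi(K,Z\times\C^l)=\pi(K,Z)\longrightarrow MU^{2p}(K)
\end{equation}
is therefore bijective. By the Pontryagin--Thom construction, it sends the class of a frame $(\Gamma,\psi)$, with $\psi$ submersive along $\Gamma$, to the class of the projection of the complex manifold $\Gamma$.

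Let $\iota:F\to M$ stand for one of the maps $F_i\to M$ or for the inclusion of $X$ in $\Omega$. We argue algebraically in the first case and holomorphically in the second. In both cases exact sequences of vector bundles on $F$ split, and every bundle is a summand of a trivial one. So for large $b$ there is a map $\lambda:F\to G_b\subset Z$ such that $TF\oplus\lambda^*\gamma$ is stably isomorphic to $\iota^*TM$. Take a closed embedding $j:F\to\C^l$. The normal bundle of the embedding $(\iota,\lambda,j)$ is stably trivial, and it becomes trivial when $l$ is increased. Lifting a basis of the conormal bundle to functions vanishing on the image, we get a frame.

With common $b$ and $l$ we obtain in this way a frame $\xi$ representing $X$ and algebraic frames $\eta_i$. The map (\ref{duality}) sends their classes to $[X]|_K$ and $[F_i]|_K$. Thus $[\xi]=\sum\pm[\eta_i]$, and Proposition~\ref{key} gives (iii).

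Finally let $p=1$, so that $X$ is the divisor of a section of a holomorphic line bundle $L$ on $\Omega$. Under each of our hypotheses, $c_1(L)$ agrees in $H^2(K,\mathbf Z)$ with the Chern class of an algebraic line bundle $L_0$ on $M$. In (A), $L_0$ is the pull-back of $\cO(W)$ by the regular map. In (B) it is trivial, by the arguments above. In (C) it is obtained by passing from cobordism to cohomology. So $L\cong L_0$ on the Stein manifold $\Int K$. There $X$ is the divisor of $\sum g_ls_l$, where the $s_l$ are regular sections generating $L_0$ and the $g_l$ are holomorphic. Take $W=\{(z,u):\sum u_ls_l(z)=0\}$.\qed

\section{The rate of approximation}\label{speed}
Approximating $g$ by polynomials of degree $\mu$ gives algebraic sets of degree $O(\mu^p)$. To reach $O(\mu^k)$ we shall arrange that $g$ depends on only $k$ regular functions. In this section $|\cdot|$ is the maximum norm and $\Delta$ is the unit polydisc in $\C^k$.

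\medskip
\pf{Proof of Theorem~\ref{rate}} To prove (A) we may assume that $K$ is a polyhedron meeting $X$.

\begin{claim}\label{bishop}
There are an open set $G$ with $K\subset G\subset\subset\Omega$ and a regular map $\tau:M\to\C^k$ such that $\tau(G)\subset\Delta$ and $\tau:X\cap G\to\Delta$ is proper.
\end{claim}
\pf{Proof of Claim~\ref{bishop}} Take a polyhedron $K_1\subset\Omega$ with $K\subset\Int K_1$. By Bishop's theorem (\cite{Bi}; \cite{GR}, Chapter VII, Section C) there is a holomorphic map $h:X\to\C^k$ such that preimages of compact sets have compact connected components. Rescale $h$ so that $|h|<1$ on $X\cap K_1$. The union $P$ of the components of $h^{-1}(\Delta)$ which meet $K_1$ is relatively compact in $X$, and $|h|=1$ on its boundary $\partial P$ in $X$.

The maps $h^\nu=(h_1^\nu,\ldots,h_k^\nu)$ tend to zero on $X\cap K_1$. By the open mapping theorem they have extensions to $\Int K_1$ which tend to zero locally uniformly. Fix $\nu$ for which the extension has norm less than $1/4$ on $K$. Holomorphic functions near $K$ which vanish on $X$ are limits, on $K$, of such functions on $\Omega$. Hence $h^\nu$ also has an extension $H$ to $\Omega$ with $|H|<1/4$ on $K$.

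Let $\tau$ be a regular map close to $2H$ on $K\cup\overline P$. Then $|\tau|<1$ on $K$ and $|\tau|>1$ on $\partial P$. Choose an open $\Omega_0\subset\subset\Omega$ containing $K\cup\overline P$, and put $G=\{z\in\Omega_0\setminus(X\setminus P):|\tau(z)|<1\}$.\qed

\begin{claim}\label{few}
There are a polydisc $\Delta'$ centered at $0$, a neighborhood $U$ of $K$ with $\tau(U)\subset\subset\Delta'$, a holomorphic map $a:\Delta'\to\C^{J'}$, and an algebraic set $W'\subset M\times\C^{J'}$ of pure codimension $p$, such that $X=(\id,a\circ\tau)^*W'$ on $U$.
\end{claim}
\pf{Proof of Claim~\ref{few}} Write $X=(\id,g)^*W$ near a polyhedron containing $G$, and let $g_\nu$ be regular maps tending to $g$ uniformly on $G$. Choose $\Delta'\subset\subset\Delta$ containing $\tau(K)$, and put $G'=G\cap\tau^{-1}(\Delta')$.

The sheaf $\tau_*\cO_{X\cap G}$ is coherent. By Nakayama's lemma, as in Claim~\ref{interp}, it is generated over $\Delta'$ by finitely many regular functions $v_1=1,v_2,\ldots,v_s$. So the map
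$$\cO(\Delta')^s\to\cO(X\cap G'),\qquad(a_l)\mapsto\sum(a_l\circ\tau)v_l,$$
is onto, hence open. Consequently there are holomorphic maps $a_l^\nu:\Delta'\to\C^J$, tending to zero, such that $g_\nu'=g_\nu+\sum_l(a_l^\nu\circ\tau)v_l$ equals $g$ on $X\cap G'$. Clearly $g_\nu'\to g$ locally uniformly on $G'$.

Let $F=(F_i)$ generate $I(W)$. The functions $f_i=F_i\circ(\id,g)$ generate the ideal sheaf of $X$. On a Stein neighborhood of $K$ in $G'$, the open mapping theorem gives $g_\nu'-g=\sum c_i^\nu f_i$ with $c_i^\nu\to0$. Hence $F\circ(\id,g_\nu')=(\mathrm{Id}+Q_\nu)f$ with matrices $Q_\nu\to0$. So, for a fixed large $\nu$, we have $X=(\id,g_\nu')^*W$ on a neighborhood $U\subset\subset G'$ of $K$. Take $a=(a_l^\nu)_l$, and let $W'$ be the preimage of $W$ under the submersion $(z,(u_l))\mapsto(z,g_\nu(z)+\sum u_lv_l(z))$.\qed

\pf{Proof of Theorem~\ref{rate} (end)} Let $a_\mu$ be the Taylor polynomial of $a$ of degree $\mu$. On $\tau(U)$ we have $|a-a_\mu|\leq C\vartheta^\mu$ with $\vartheta<1$. Put
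$$T_\mu=\{z\in M:(z,a_\mu(\tau(z)))\in W'\},$$
and let $X_\mu$ be the union of the $k$-dimensional components of $T_\mu$. By Lemma~\ref{pert}, for large $\mu$ we have $\delta_K(X,X_\mu)\leq C\vartheta^{\alpha\mu}$, and $X_\mu\to X$ as chains near $K$.

A general affine subspace $\Lambda\subset\C^m$ of codimension $k$ meets $X_\mu$ in $\deg X_\mu$ points, all of them isolated in $T_\mu\cap\Lambda$. We count them in two ways.

First, $T_\mu\cap\Lambda$ is isomorphic to the intersection of $W'$ with the graph of $a_\mu\circ\tau$ over the $p$-dimensional set $M\cap\Lambda$. This graph has degree $O(\mu^p)$. Secondly, $T_\mu\cap\Lambda$ is isomorphic to
$$\{(z,y,u):z\in\Lambda,\ y=\tau(z),\ (z,u)\in W'\}\cap\{(z,y,u):u=a_\mu(y)\}.$$
Here the first set has degree bounded independently of $\mu$ and $\Lambda$, and the second has degree at most $\mu^k$. The B\'ezout inequality gives $\deg X_\mu\leq C_1\mu^q$. Taking $Y_d=X_\mu$ with $\mu=\lfloor(d/C_1)^{1/q}\rfloor$ proves (A).

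\medskip
For (B), let $m_0=1$ and $m_j=(l_j+1)m_{j-1}$, with increasing positive integers $l_j$ to be chosen. Put $f(t)=\sum_{i\geq0}t^{m_i}$ and $f_j(t)=\sum_{i<j}t^{m_i}$. Define
$$X=\{(x,y)\in\Delta\times\C^p:y_i=f(x_i)\mbox{ for }i\leq q,\ y_i=0\mbox{ for }i>q\},$$
and $K=\{|x|\leq1/2,\ |y|\leq2\}$. Note that $|f|\leq1$ for $|t|\leq1/2$, and $|f'|\leq16$ for $|t|\leq3/4$.

Let $j\geq1$. Suppose that $Y$ is algebraic of pure dimension $k$ with $\delta_K(X,Y)\leq c_02^{-m_j}$, where $c_0\in(0,1)$ is a small absolute constant. Then $Y\cap\Int K$ is nonempty, and $Y\cap K$ does not meet $\{|y|=2\}$. So $Y\cap\Int K$ is a branched cover of $\{|x|<1/2\}$. On this cover,
$$|y_i-f_j(x_i)-x_i^{m_j}|\leq\tfrac34\,2^{-m_j}\qquad(i\leq q).$$
By Rouch\'e's theorem, the map
$$\big(y_1-f_j(x_1),\ldots,y_q-f_j(x_q),x_{q+1},\ldots,x_k\big)$$
takes a general small value at $m_j^q$ or more isolated points of $Y$. The B\'ezout inequality gives $m_j^q\leq m_{j-1}^q\deg Y$, that is, $\deg Y\geq(l_j+1)^q$.

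Thus, for $d=l_j^q$, every $Y$ of degree at most $d$ satisfies
$$\delta_K(X,Y)>c_02^{-m_j}\geq c_0\exp(-2m_{j-1}d^{1/q}).$$
It suffices to choose the $l_j$ inductively so that $\omega(l_j^q)\geq2m_{j-1}+|\log c_0|$.\qed

For $M=\C^n$ we obtain the following

\begin{corollary}\label{co}
Let $X$ be a purely $k$-dimensional analytic subset of a Runge domain $\Omega\subset\C^n$. Assume one of the following:

{\rm(a)} $\Omega$ is contractible;

{\rm(b)} $2k\leq n$;

{\rm(c)} $\Omega=\Omega'\times\C^p$ and the projection of $X$ to $\Omega'$ is proper.

\noindent Then on every relatively compact open subset of $\Omega$, the set $X$ is the pull-back of an algebraic set of codimension $p$ by a holomorphic map to an affine space. It is a limit of algebraic sets, with the rate given in Theorem~\ref{rate}(A). If {\rm(a)} holds and $X$ is nonsingular, all these algebraic sets can be chosen nonsingular.
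\end{corollary}
\pf{Proof} In each case Theorem~\ref{main}(B) applies. This is clear for (a). For (b), recall that $H_j(\Omega,\mathbf Z)=0$ for $j\geq n$ and that $H_{n-1}(\Omega,\mathbf Z)$ has no torsion \cite{AN}. In case (c) a compact set is moved off $X$ by a translation along $\C^p$.

For the last assertion fix a polyhedron $K$. Write $X=\sigma^*W$, with $W\subset\C^L$, on an open set in which a neighborhood of $K$ is contractible. As in the proof of Lemma~\ref{pert}, $\sigma$ takes values in $V=\C^L\setminus\mathrm{Sing}\,W$. Being the complement of an algebraic set of codimension at least two, $V$ is flexible \cite{FKZ}, and in particular algebraically elliptic.

For a small closed ball $B\subset\C^L$, the map $(z,w)\mapsto\sigma(z)+w$ from a Stein neighborhood of $K\times B$ to $V$ is null-homotopic. By the Oka principle the homotopy can be taken through holomorphic maps. Hence this map is a uniform limit, on $K\times B$, of regular maps $S:\C^n\times\C^L\to V$ (\cite{F3}, Theorem 3.1). Regular maps from an affine manifold to a flexible one can be approximated by regular maps which are everywhere transversal to a given submanifold (\cite{Ku}, Theorem 1.1 and Corollary 1.2). So we may take $S$ transversal to $W\cap V$.

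Then $W_1=S^{-1}(W)$ is nonsingular of pure codimension $p$. If the approximation is close enough, the equation $S(z,w)=\sigma(z)$ has a holomorphic solution $w=g(z)$ on $\Int K$, and there $X=(\id,g)^*W_1$.

With such presentations, the set $W'$ of Claim~\ref{few} is nonsingular. Add to $a_\mu$ a general constant of norm less than $\vartheta^\mu$. By Sard's theorem, $T_\mu$ becomes nonsingular of pure dimension $k$, and the estimates are unchanged.\qed

\end{document}
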